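\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bK}{\mathbf K}
\newcommand{\bE}{\mathbf E}
\newcommand{\bz}{\mathbf z}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bW}{\mathbf W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Numbers of bounded additive complexity]{The $abc$ and Vojta inequalities for numbers of bounded additive complexity}
\author{Claude}
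\date{Autonomous unpublished manuscript}

\begin{abstract}
A number has additive complexity at most $k$ if it can be built from a fixed finitely generated multiplicative group by $k$ additions and any number of multiplications and divisions. We prove Vojta's Main Conjecture, on every smooth projective variety over a number field, for the points whose coordinates have bounded additive complexity. We also prove that $c\le C\lcm(\alpha_1,\dots,\alpha_s)^{1+\eps}$ whenever coprime integers with $a+b=c$ are products of arbitrary powers of boundedly many such integers $\alpha_j$. In particular, the Fermat--Catalan conjecture holds for bases of bounded additive complexity, with all bases and exponents varying. The results are unconditional but ineffective.
\end{abstract}

\maketitle

\section{Introduction}

The $abc$ conjecture of Masser and Oesterl\'e predicts that coprime positive integers with $a+b=c$ satisfy $c\le C(\eps)\rad(abc)^{1+\eps}$. Its analogue for polynomials, due to Stothers \cite{St} and Mason \cite{Ma}, has a short proof, because polynomials can be differentiated. For integers, the bound of Stewart and Yu \cite{SY} is exponential in a power of the radical. One consequence of $abc$ would be the Fermat--Catalan conjecture: only finitely many triples of coprime powers satisfy
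\begin{equation}\label{eq:FC}
x^p+y^q=z^r,\qquad 1/p+1/q+1/r<1.
\end{equation}
Darmon and Granville \cite{DG} proved this for each fixed $(p,q,r)$. In higher dimension the corresponding problem is Vojta's Main Conjecture \cite[Conjecture 3.4.3]{Vo}, which implies that of Bombieri and Lang.

Much more is known when the unknowns lie in a fixed finitely generated multiplicative group. Linear equations were treated by Evertse \cite{Ev84} and by van der Poorten and Schlickewei \cite{PS}, and arbitrary equations by Laurent \cite{Lau}. The gcd bound of Bugeaud, Corvaja and Zannier \cite{BCZ} and its extensions by Corvaja and Zannier \cite{CZ} and Levin \cite{Le} give cases of Vojta's inequality for such points. Grieve and Wang \cite{GW} allowed varying coefficients of small height.

These theorems do not cover arbitrary powers of generators which themselves vary, such as $(2^a+3^b)^p$. Amoroso, Masser and Zannier \cite{AMZ} dealt with generators that are values of fixed functions at one point of a curve. Equations with closely related bases, like $F_n^x+F_{n+1}^x=F_m^y$ in Fibonacci numbers, have been solved individually \cite{HL}. For independently varying sums of two units, Bilu and Luca \cite{BL} recently classified the multiplicative relations between two sums, and between three sums under a form of $abc$.

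Here we allow the generators to vary in a much larger set. Let $K$ be a number field and $\Gamma\subset K^*$ a finitely generated group containing $-1$. We say that $\alpha\in K^*$ has \emph{additive complexity at most $k$}, and write $\alpha\in\cA_k$, if there are groups
$$
\Gamma=G_0\subset G_1\subset\dots\subset G_k\subset K^*,\qquad \alpha\in G_k,
$$
where $G_i$ is generated by $G_{i-1}$ and one non-zero sum of two elements of $G_{i-1}$. Thus additions are counted, while multiplications and divisions are free. For polynomials this way of counting is classical \cite{BC}. For every fixed $k$ we shall prove
\begin{itemize}
\item Vojta's Main Conjecture for points with coordinates in $\cA_k\cup\{0\}$;
\item an $abc$ inequality with exponent $1+\eps$ for products of arbitrary powers of boundedly many elements of $\cA_k$;
\item the Fermat--Catalan conjecture for bases in $\cA_k$.
\end{itemize}

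For suitable $K$, $\Gamma$ and $k$, the set $\cA_k$ contains all positive integers with a given number of non-zero digits in a given base. The same is true of the non-zero terms of a given simple linear recurrence, and of the non-zero values of a nested expression such as
$$
\big((2^a+3^b)^c-5^d\big)^e+7^f.
$$
So \eqref{eq:FC} has only finitely many solutions in coprime powers of Fibonacci numbers, or of such nested expressions. The unrestricted conjectures are not settled here. Moreover, our $abc$ inequality involves the least common multiple of the bases, which is the radical when the bases are the primes dividing $abc$.

The proof has three steps. First we show that certain power products, whose heights may have very different orders of magnitude, are algebraically independent and satisfy approximation and gcd bounds. Then we write any sequence of counterexamples as rational functions of such products. Finally we differentiate these rational functions, as in the theorem of Mason and Stothers and in the equidimensional value distribution theory of Carlson and Griffiths \cite{CG}.

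The first step uses Roth's method with Faltings' Product theorem \cite{Fa}, in the manner of Faltings and W\"ustholz \cite{FW}. The count in codimension two is modelled on \cite{CZ,Le}. As in \cite{AMZ}, we use that divided derivatives of a high power are small compared with the power itself. We handle sequences by an ultrapower, following Robinson and Roquette \cite{RR}.

\section{The results}

The absolute values of $K$ are normalized so that the product formula holds and $h(x)=\sum_v\log^+|x|_v$ is the absolute logarithmic height.

Our general statement concerns sequences. Fix a non-principal ultrafilter on $\mathbb N$. ``Almost all $n$'' means all $n$ in some set of the ultrafilter, and sequences which agree for almost all $n$ are identified. The sequences in $K$ then form a field $\bK\supset K$, and those in $\Z$ form a ring $\bE$. Heights, absolute values and powers $x^e$ with $x\in\bK^*$, $e\in\bE$ are taken termwise. The symbols $O$, $o$ and $\asymp$ refer to almost all $n$. Any two positive sequences satisfy exactly one of $x=o(y)$, $x\asymp y$, $y=o(x)$. A sequence with finitely many values is constant, so by Northcott's theorem $h(x)=O(1)$ if and only if $x\in K$.

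\begin{theorem}\label{th:main}
Let $\alpha_1,\dots,\alpha_s\in\bK$ be sequences in $\cA_k\cup\{0\}$, not all constant, and put $H=\max_jh(\alpha_j)$. Then the $\alpha_j$ lie in a field $F=K(z_1,\dots,z_r)\subset\bK$, where the $z_l$ are algebraically independent over $K$ and have height $O(H)$. Moreover, each derivation $\partial=z_l\,\partial/\partial z_l$ of $F$ and each $g\in F^*$ satisfy
\begin{align}
\log^+|\partial g/g|_v&=o(H)\quad\text{for every place }v,\label{eq:LD1}\\
\sum_v\log^+\frac{|\partial g|_v}{\max(1,|g|_v)^2}&=o(H).\label{eq:LD2}
\end{align}
\end{theorem}

Sections \ref{sec:lemmas}--\ref{sec:param} contain the proof, apart from one lemma which is postponed to Section \ref{sec:key}.

For the first application let $X\subset\mathbb P^N$ be a smooth projective variety of positive dimension over $K$, with canonical class $K_X$. Let $X(\cA_k)$ be the set of its points having homogeneous coordinates in $\cA_k\cup\{0\}$. For a divisor $D$ and a finite set $S$ of places, $m_S(D,\cdot)$ denotes the sum over $S$ of Weil functions for $D$.

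\begin{theorem}\label{th:vojta}
\textup{(i)} Every irreducible component of the Zariski closure of $X(\cA_k)$ is unirational over $K$.

\textup{(ii)} Let $D$ be a simple normal crossings divisor on $X$ and let $\eps>0$. Then
$$
m_S(D,x)+h_{K_X}(x)\le\eps h(x)
$$
for all $x\in X(\cA_k)$ outside a proper Zariski closed subset of $X$.
\end{theorem}

We prove this in Section \ref{sec:vojta}. The second application bounds products of powers in terms of the bases alone.

\begin{theorem}\label{th:abc}
Fix $k,s,t\ge1$, $\eps>0$ and a finite set $S$ of places. There is a constant $C$, depending only on these data, $K$ and $\Gamma$, with the following properties. Let $\alpha_1,\dots,\alpha_s\in\cA_k$, let $G$ be the group generated by them and $\Gamma$, and put
$$
\fn=\sum_{v\nmid\infty}\max_j\big|\log|\alpha_j|_v\big|.
$$
\begin{itemize}
\item[(i)] If $x$ and $1-x$ lie in $G$, then $h(x)\le(1+\eps)\fn+C$.
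\item[(ii)] If $1\ne x\in G$, then $\sum_{v\in S}\log^+|1-x|_v^{-1}\le\fn+\eps h(x)+C$.
\item[(iii)] If $x_1+\dots+x_t=1$ with $x_i\in G$ and no vanishing subsum, then $\max_ih(x_i)\le C(\fn+1)$.
\item[(iv)] If $x_1,x_2\in G$ are multiplicatively independent, then
$$
\sum_v\min_i\log^+|1-x_i|_v^{-1}\le\eps\max_ih(x_i)+C(\fn+1).
$$
\end{itemize}
\end{theorem}

\begin{corollary}
Fix $K,\Gamma,k,s$ and $\eps>0$. There is a constant $C$ such that the following holds for positive integers $\alpha_1,\dots,\alpha_s,x,y,z\in\cA_k$.
\begin{itemize}
\item[(a)] If $a+b=c$, where $a,b,c$ are coprime positive integers and products of powers of the $\alpha_j$, then $c\le C\lcm(\alpha_1,\dots,\alpha_s)^{1+\eps}$.
\item[(b)] If $x,y,z$ are coprime and satisfy \eqref{eq:FC}, then $z^r\le C$.
\item[(c)] If $p,q\ge2$ and $x^p>y^q$, then $x^p-y^q\ge C^{-1}(x^p)^{1-1/p-1/q-\eps}$.
\end{itemize}
\end{corollary}

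The equation $1+(2^n-1)=2^n$ shows that no exponent below $1$ is possible in (a). Theorem \ref{th:abc} and the Corollary are proved in Section \ref{sec:abc}.

\section{Some preliminary lemmas}\label{sec:lemmas}

An infinite place has the form $|\cdot|^{\sigma_v}$ for a complex embedding, and $\sum_{v\mid\infty}\sigma_v=1$. For a Laurent polynomial $Q$ over $K$ with coefficients $c_\mu$, put $|Q|_v=(\sum|c_\mu|)^{\sigma_v}$ if $v\mid\infty$ and $|Q|_v=\max|c_\mu|_v$ otherwise. Then $\ell(Q)=\sum_v\log^+|Q|_v$ satisfies
$$
\ell(PQ)\le\ell(P)+\ell(Q),\qquad \ell(P+Q)\le\ell(P)+\ell(Q)+\log2.
$$
By $h(Q)$ we mean the projective height of the coefficients.

A \emph{frame} consists of tuples $\bz_b\in(\bK^*)^{r_b}$, where $1\le b\le B$, and positive sequences $H_0=1,H_1,\dots,H_B$ with $H_{b-1}=o(H_b)$. We allow $B=0$. Writing $F_b=K(\bz_1,\dots,\bz_b)$, we require:
\begin{itemize}
\item[(F1)] $h(\bz_b^\mu)\asymp H_b$ for every non-zero $\mu\in\Z^{r_b}$.
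\item[(F2)] Each coordinate of $\bz_b$ is a finite product of powers $\alpha^e$ with $\alpha\in F_c^*$, $c<b$, $e\in\bE$ and $|e|H_c=O(H_b)$.
\end{itemize}
Elements of $F_b$ have height $O(H_b)$. For $b\ge1$ the elements of $\bK$ of height $o(H_b)$ form a field $\bK_b\supset F_{b-1}$.

A \emph{form of level $b$} is a non-zero Laurent polynomial $f\in\bK_b[\bZ_b^{\pm1}]$ in a tuple $\bZ_b$ of $r_b$ variables. We write $f(z)=f(\bz_b)$ and $H_f=H_b$, and put
$$
\|f\|_v=\max_{\mu\in\supp f}|\bz_b^\mu|_v,\qquad N(f)=\sum_v\log\|f\|_v.
$$
Newton polytopes add under multiplication, so $N(fg)=N(f)+N(g)$. By (F1), $N(f)\asymp H_b$ if $f$ has at least two terms. When $f(z)\ne0$, put
$$
\lambda_v(f)=\log\|f\|_v-\log|f(z)|_v,\qquad \Lambda_v(f)=\lambda_v^+(f)/H_f,
$$
where $\lambda^\pm=\max(\pm\lambda,0)$. Since $\lambda_v^-(f)\le\log^+|f|_v$, the product formula gives
\begin{equation}\label{eq:FMT}
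\sum_v\lambda_v^-(f)=o(H_b),\qquad \sum_v\lambda_v^+(f)=N(f)+o(H_b).
\end{equation}
Let $\omega_{b,v}$ be the maximum of $\big|\log|z|_v\big|$ over the coordinates $z$ of $\bz_b$. Uniformly in $v$,
\begin{equation}\label{eq:local}
\big|\log|f(z)|_v+\lambda_v^+(f)\big|\le\lambda_v^-(f)+O(\omega_{b,v}).
\end{equation}

Two forms are \emph{independent} if their levels differ, or if they have the same level and are coprime. Coprimality is unaffected by field extensions. It also passes to the $n$th terms for almost all $n$, since common factors have bounded degree. In each class of associated irreducible elements of $F_{b-1}[\bZ_b^{\pm1}]$ we choose an ordinary polynomial and call it a \emph{prime form}. Distinct prime forms are independent.

A \emph{unit sequence} is an element of $\bK^*$ whose terms lie in a fixed finitely generated subgroup of $K^*$. The \emph{hull} $\cH$ of the frame is the group of finite products of powers $\alpha^e$ with $\alpha\in F_B^*$ and $e\in\bE$.

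\begin{lemma}\label{le:factor}
Every $u\in\cH$ can be written as
\begin{equation}\label{eq:factor}
u=w\prod_ff(z)^{e_f},
\end{equation}
with a unit sequence $w$, finitely many prime forms $f$, and $e_f\in\bE$. If $u\in F_b^*$, we may arrange that only levels $\le b$ occur and that $h(w)$ and all $|e_f|H_f$ are $O(H_b)$. If $u$ is a coordinate of $\bz_b$, only levels $<b$ are needed.
\end{lemma}

\begin{proof}
We use induction on $b$, the case $b=0$ being clear. For a coordinate of $\bz_b$, insert in (F2) the expressions already found at lower levels. An element of $F_b^*$ is the value of a rational function over $F_{b-1}$. Factoring this function writes the element as $\alpha\bz_b^\mu\prod f(z)^{e_f}$, where $\alpha\in F_{b-1}^*$ and the $e_f\in\Z$ are the multiplicities of prime forms of level $b$. Now expand $\alpha$ and $\bz_b^\mu$. The statement for $\cH$ follows by taking powers and products.
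\end{proof}

We shall compare \emph{families} $x=(x_v)_v$ of non-negative sequences which, for each $n$, vanish at all but finitely many places. Call $x$ \emph{diffuse} if $x_v=o(1)$ for each fixed $v$. Write
$$
x\perp y\quad\text{if}\quad\sum_v\min(x_v,y_v)=o(1).
$$
For given $x$, this relation is preserved under adding families $y$, multiplying them by $O(1)$ and decreasing them. It holds if $\sum_vy_v=o(1)$. It also holds if $x$ is diffuse and $y$ is supported on a fixed finite set.

\begin{lemma}\label{le:dom}
Suppose that $f(z)\ne0$ for all forms of level $<b$. If $x$ is diffuse and $x\perp\Lambda(f)$ for all prime forms of level $<b$, then $x\perp(\omega_{c,v}/H_c)_v$ for $1\le c\le b$.
\end{lemma}

\begin{proof}
We use induction on $c$. By \eqref{eq:FMT}, \eqref{eq:local} and the induction hypothesis, $x\perp(|\log|f(z)|_v|/H_f)_v$ for every prime form $f$ of level $<c$. By Lemma \ref{le:factor}, outside a fixed finite set of places $\omega_{c,v}/H_c$ is at most a constant times a finite sum of these families.
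\end{proof}

The two remaining lemmas are known. The first is Faltings' Product theorem, in the form that we need.

\begin{lemma}\label{le:product}
Let $M\ge2$, $k_1,\dots,k_M\ge1$ and $0<\theta<1$. There is a number $\Delta\ge1$, depending only on these data, with the following property. Let $d_1,\dots,d_M$ be positive integers with $d_\beta\ge\Delta d_{\beta+1}$. Let $P\ne0$ be a polynomial over $K$ in $M$ blocks of $k_1,\dots,k_M$ variables, of degree at most $d_\beta$ in block $\beta$. Suppose that all partial derivatives $\partial^\tau P$ with $\sum_\beta|\tau_\beta|/d_\beta\le\theta$ vanish at $(x_1,\dots,x_M)\in\prod K^{k_\beta}$. Then some $x_\beta$ is a zero of a non-zero polynomial over $K$ of degree at most $\Delta$ and height at most $\Delta(d_1+h(P))/d_\beta$.
\end{lemma}

\begin{proof}
Homogenize $P$ and apply the explicit Product theorem of Evertse \cite[\S1, Corollary]{Ev95}; see also \cite{Re}. It places some $x_\beta$ on a proper subvariety $Y\subset\mathbb P^{k_\beta}$ of bounded degree and of height $O((d_1+h(P))/d_\beta)$, defined over an extension of $K$ of bounded degree. The Chow form of $Y$ yields equations for $Y$ of bounded degree and of height at most $h(Y)+O(1)$. Take a non-zero one, multiply its conjugates over $K$, and dehomogenize.
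\end{proof}

\begin{lemma}[Siegel's lemma \cite{BV}]\label{le:siegel}
Consider homogeneous linear equations over $K$ in $N$ unknowns, each of height at most $h$. If the solution space has dimension $D>0$, there is a non-zero solution of projective height at most $(N/D)(h+\log N)+O_K(1)$.
\end{lemma}

\section{Applying the Product theorem}\label{sec:product}

\begin{proposition}
In every frame the following statements hold.
\begin{itemize}
\item[(P1)] $f(z)\ne0$ for every form $f$.
\item[(P2)] $\Lambda(f)$ is diffuse for every form $f$.
\item[(P3)] $\Lambda(f)\perp\Lambda(g)$ whenever $f$ and $g$ are independent.
\end{itemize}
\end{proposition}

We argue by induction on the total number $r=r_1+\dots+r_B$ of coordinates. There is nothing to prove if $r=0$. Assume the Proposition for all frames with fewer than $r$ coordinates.

\subsection*{Proof of (P1)}
Only level $B$ needs attention. Call a form of this level \emph{flat} if its support lies in an affine hyperplane of $\R^{r_B}$. After division by a monomial, a flat form $f$ is either an element of $\bK_B$ or a form in a smaller frame, obtained by replacing $\bz_B$ with $r_B-1$ independent monomials in it. Thus $f(z)\ne0$, the family $\Lambda(f)$ is diffuse, and $\Lambda(f)\perp\Lambda(g)$ for all $g$ of lower level. Lemma \ref{le:dom} gives
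\begin{equation}\label{eq:flat}
\Lambda(f)\perp(\omega_{B,v}/H_B)_v\qquad\text{for flat }f.
\end{equation}

Suppose now that $f(z)=0$, so that $f$ is not flat. There is a constant $c>0$ such that, on every affinely spanning subset of $\supp f$, the largest and smallest values of $\log|\bz_B^\mu|_v$ differ by at least $c\,\omega_{B,v}$. For given $n$ and $v$, order $\supp f$ by decreasing $|\bz_B^\mu|_v$. Let $I$ be the longest initial segment lying in a hyperplane, and let $f_I$ be the corresponding subsum of $f$. The next exponent completes $I$ to a spanning set. Since $-f_I(z)$ is the sum of the remaining terms,
$$
\lambda_v(f_I)\ge c\,\omega_{B,v}-\log^+|f|_v.
$$
Hence, with $f_I$ running through all flat subsums,
$$
c\sum_v\omega_{B,v}\le\sum_I\sum_v\min\big(\lambda_v^+(f_I),c\,\omega_{B,v}\big)+\ell(f)=o(H_B)
$$
by \eqref{eq:flat}. This contradicts (F1). \qed

\subsection*{A change of variables}
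Fix two forms $f,g$. Multiplying them by monomials, we may assume that they are ordinary polynomials. List all coordinates of the frame as $z_1,\dots,z_r$, with variables $Z_1,\dots,Z_r$, and put $H_{(l)}=H_b$ if $z_l$ has level $b$. By Lemma \ref{le:factor},
$$
z_l=w_l\prod_jf_j(z)^{e_{lj}},\qquad h(w_l)=O(H_{(l)}),\qquad |e_{lj}|H_{f_j}=O(H_{(l)}),
$$
where the $f_j$ are distinct prime forms, and only those of lower level than $z_l$ occur.

For almost all $n$, the $n$th term of $f_j$ is a polynomial over $K$ in the variables of its own level only. From now on its coefficients are treated as constants. Define, for each such $n$,
$$
W_l=Z_l\prod_jf_j^{-e_{lj}}\in K(Z_1,\dots,Z_r).
$$
This change of variables is triangular, hence birational, and $W_l$ takes the value $w_l$ at $z$. Let $R_b$ be the ring of Laurent polynomials over $K$ in the $W_l$ of level $\le b$. For $0\ne Q\in R_B$ let $M_v(Q)$ be the maximum of $|w^\nu|_v$ over the monomials $W^\nu$ of $Q$. This quantity is multiplicative in $Q$.

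We call the $Z_l$ and the forms $f_j,f,g$ \emph{letters}. A product $\prod\varphi^{n_\varphi}$ of letters, with integer exponents, has \emph{size} $\sum|n_\varphi|H_\varphi$. Thus $W_l$ has size $O(H_{(l)})$. A sequence $Q$ of elements of $R_b$ is \emph{$b$-moderate} if it is a product of letters of size $O(H_b)$, if $\ell(Q)=o(H_b)$, and if the exponents of each $W_l$ in $Q$ are $O(H_b/H_{(l)})$. Products of $b$-moderate elements are $b$-moderate. So is $Q^e$, if $Q$ is $c$-moderate with $c\le b$ and $0\le e=O(H_b/H_c)$.

\begin{lemma}\label{le:lift}
To each form $\varphi\in\{f_j,f,g\}$, of level $b$ say, we can attach a $b$-moderate $\tilde\varphi$ such that:
\begin{itemize}
\item[(i)] $\tilde\varphi/\varphi$ is a product of powers $\tilde f_j^{\,E}$ with $f_j$ of level $<b$ and $|E|H_{f_j}=O(H_b)$;
\item[(ii)] independent forms give coprime elements of $R_B$;
\item[(iii)] $\log|\tilde\varphi(w)|_v\le\log M_v(\tilde\varphi)-\lambda_v^+(\varphi)+\epsilon_v$, where $\epsilon_v\ge0$ and $\sum_v\epsilon_v=o(H_b)$.
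\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $b$. Write $\varphi=\sum c_\mu\bZ_b^\mu$, and let $\bW_b$ be the tuple of the $W_l$ of level $b$. By (i) at lower levels, for $\mu\in\supp\varphi$ we have
$$
\bZ_b^\mu=\bW_b^\mu\prod_j\tilde f_j^{\,E_{\mu j}},\qquad|E_{\mu j}|H_{f_j}=O(H_b),
$$
the product being over levels $<b$. Put $E_j=\min_\mu E_{\mu j}$ and
$$
Q_\mu=\prod_j\tilde f_j^{\,E_{\mu j}-E_j}\in R_{b-1},\qquad
\tilde\varphi=\varphi\prod_j\tilde f_j^{\,-E_j}=\sum_\mu c_\mu\bW_b^\mu Q_\mu.
$$
The $Q_\mu$ are $b$-moderate and $h(c_\mu)=o(H_b)$. Hence $\tilde\varphi$ is $b$-moderate, and (i) holds.

The $\tilde f_j$ of lower level are pairwise coprime, and each of them is omitted from some $Q_\mu$. So the $Q_\mu$ have no common factor, and $\tilde\varphi$ is coprime to every non-zero element of $R_{b-1}$. Over the fraction field of $R_{b-1}$, we obtain $\tilde\varphi$ from $\varphi$ by scaling the variables and multiplying by a constant. Thus coprime forms of level $b$ remain coprime over this field, and then in $R_b$ by Gauss' lemma. This proves (ii).

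Finally, the definition of $\lambda_v$ gives
$$
|\tilde\varphi(w)|_v=e^{-\lambda_v(\varphi)}\max_\mu|(\bW_b^\mu Q_\mu)(w)|_v
\le e^{-\lambda_v(\varphi)}M_v(\tilde\varphi)\max_\mu|Q_\mu|_v,
$$
because the $\bW_b^\mu Q_\mu$ have disjoint supports. So (iii) holds with $\epsilon_v=\lambda_v^-(\varphi)+\sum_\mu\log^+|Q_\mu|_v$.
\end{proof}

Put $H=H_B$, $A=\tilde f^{\lceil H/H_f\rceil}$ and $A'=\tilde g^{\lceil H/H_g\rceil}$. These are $B$-moderate, and there is a family $\epsilon$ with $\sum_v\epsilon_v=o(1)$ such that
\begin{equation}\label{eq:A}
\begin{split}
\log|A(w)|_v&\le\log M_v(A)-H(\Lambda_v(f)-\epsilon_v),\\
\log|A'(w)|_v&\le\log M_v(A')-H(\Lambda_v(g)-\epsilon_v).
\end{split}
\end{equation}
Let $S$ be any fixed finite set of places which contains the infinite ones and outside which all $w_l$ are units. Choose $C_1\ge1$ such that, for almost all $n$, the exponents of $W_l$ in $A$ and $A'$ have absolute value at most $C_1H/H_{(l)}$, and $\sum_l|\log|w_l|_v|/H_{(l)}\le C_1$ for all $v$.

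\subsection*{Several indices at once}
Let $m\ge2$ and $0<\kappa\le1/(32rC_1)$. Take indices $n_1,\dots,n_m$ and a number $L$ which is large in terms of them. For each index we use a separate copy of the variables, and $z,w$ now denote the points formed by all $m$ copies.

Let $\cB_i$ be the set of monomials $W^\nu$ of the $i$th copy with
$$
0\le\nu_l<D_{il}:=\lceil L/H_{(l)}(n_i)\rceil,
$$
and let $V_i$ be its span. The set $\cB=\cB_1\cdots\cB_m$ is a basis of $V=V_1\otimes\dots\otimes V_m$. Put
$$
a_i=\lfloor\kappa L/H(n_i)\rfloor,\qquad A_i=A(n_i)^{a_i},\qquad A_i'=A'(n_i)^{a_i},
$$
so that $\kappa L/2\le a_iH(n_i)\le\kappa L$. The highest and lowest exponents of $W_l$ in $A_i$ differ by $u_{il}D_{il}$, where $0\le u_{il}\le2C_1\kappa$. The multiples of $A_i$ lying in $V_i$ therefore have a basis consisting of
\begin{equation}\label{eq:count}
|\cB_i|\prod_l(1-u_{il})
\end{equation}
elements $W^\nu A_i$ with $\nu\in\Z^r$. The same holds for $A_i'$ with numbers $u_{il}'\le 2C_1\kappa$, and for $A_iA_i'$ with $u_{il}+u_{il}'$.

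Attach to each $W^\nu\in\cB$ the vector $(\log|w^\nu|_v)_{v\in S}$. Its coordinates sum to zero, and each copy contributes at most $C_1L$ in absolute value to each coordinate. Cut $\R^S$ into a grid of cubes of side $L$, and let $\cM\subset\cB$ be the set of monomials belonging to a most populated cube. Put $t_v=\max_{\cM}\log|w^\nu|_v$, so that $t_v=0$ outside $S$. Then
\begin{equation}\label{eq:cell}
|\cM|\ge(2C_1m+2)^{-|S|}|\cB|,\qquad\sum_vt_v\le|S|L.
\end{equation}

Let $\cE$ be the set of those elements of $V$ which are products of a Laurent monomial in the $W$ and some of $A_1,A_1',\dots,A_m,A_m'$, each taken at most once. The following lemma uses only (P1). Its proof is in Section \ref{sec:key}.

\begin{lemma}\label{le:key}
Fix $S$, $m$ and $\kappa$. There are a set $\mathcal N$ in the ultrafilter and a number $\Omega$ with the following property. Let $n_1,\dots,n_m\in\mathcal N$ satisfy $H_1(n_{i+1})\ge\Omega H(n_i)$, and let $L$ be large enough. If the spans of $\cP_0,\dots,\cP_m\subset\cE$ intersect in a space of dimension at least $|\cM|/2$, then
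$$
\sum_v\min_j\max_{\Pi\in\cP_j}\log|\Pi(w)|_v\ge-L.
$$
\end{lemma}

Since $H_1$ is unbounded, such indices can be chosen one after another, and at each stage almost all $n$ are available.

\subsection*{Proof of (P2)}
Take $g=f$. If (P2) fails, there are a place $v_0$ and $\delta>0$ with $\Lambda_{v_0}(f)-\epsilon_{v_0}\ge\delta$ for almost all $n$. We may assume that $v_0\in S$. Put $\kappa=1/(32rC_1)$, let $m$ be large, and choose indices as in Lemma \ref{le:key} at which this inequality holds.

Order the Laurent monomials totally, compatibly with multiplication, so as to refine their order by $|w^\nu|_{v_0}$. By \eqref{eq:count}, at least $\frac{15}{16}|\cB_i|$ elements $W^\nu A_i$ lie in $V_i$. Their leading monomials are distinct, and the other monomials of $\cB_i$ complete them to a basis of $V_i$. The product basis of $V$ lies in $\cE$, and its leading monomials run once through $\cB$. Consequently its elements $\Pi$ with $\log M_{v_0}(\Pi)\le t_{v_0}$ span a space containing $\cM$.

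Let $\cP_1=\dots=\cP_m$ consist of those among these elements which have a factor of the type $W^\nu A_i$ for at least $m/2$ values of $i$. We have discarded at most $2^m16^{-m/2}|\cB|=2^{-m}|\cB|$ elements. For large $m$ this is at most $|\cM|/2$ by \eqref{eq:cell}, so Lemma \ref{le:key} applies with $\cP_0=\cM$. By \eqref{eq:A},
$$
\log|\Pi(w)|_{v_0}\le t_{v_0}-m\kappa\delta L/4\qquad(\Pi\in\cP_1).
$$
Using $\cP_1$ at $v_0$ and $\cP_0$ elsewhere, we get $-L\le|S|L-m\kappa\delta L/4$. This is false for large $m$. \qed

\subsection*{Proof of (P3)}
Let $f,g$ be independent and put $y_v=\min(\Lambda_v(f),\Lambda_v(g))$. Suppose that $\sum_vy_v\ge3\delta>0$ for almost all $n$.

Let $J_i$ be spanned by the elements $W^\nu A_i$ and $W^\nu A_i'$ of $V_i$. By Lemma \ref{le:lift}, a common multiple of $A_i$ and $A_i'$ is a multiple of $A_iA_i'$. So \eqref{eq:count} gives
$$
\frac{\dim J_i}{|\cB_i|}=\prod_l(1-u_{il})+\prod_l(1-u_{il}')-\prod_l(1-u_{il}-u_{il}')\ge1-C_2\kappa^2,
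$$
where $C_2=8r^2C_1^2$. Let $\cP_0=\cM$. For $i\ge1$ let $\cP_i$ consist of the above generators of $J_i$, multiplied by all monomials in $\prod_{j\ne i}\cB_j$.

Let $\cM_i$ be the set of monomials in $\cB$ which differ from an element of $\cM$ only in the $i$th copy. Their vectors meet at most $C_3=(4C_1+3)^{|S|}$ cubes. Our cube was a most populated one, so $|\cM_i|\le C_3|\cM|$. On the span of $\cM_i$, and hence on that of $\cM$, membership in the span of $\cP_i$ imposes at most $C_2C_3\kappa^2|\cM|$ linear conditions. Thus Lemma \ref{le:key} applies for large $m$ with
$$
\kappa=(2C_2C_3m)^{-1/2}.
$$

We choose the $n_i$ in turn. Let $T_i$ be the finite set of places outside $S\cup T_1\cup\dots\cup T_{i-1}$ at which $y_v(n_i)>0$. By (P2) the family $y$ is diffuse, so we can arrange that $\sum_{v\in T_i}y_v(n_i)\ge2\delta$ and $\sum_v\epsilon_v(n_i)\le\delta$. All monomials are units outside $S$, so \eqref{eq:A} gives
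$$
\sum_{v\in T_i}\max_{\Pi\in\cP_i}\log|\Pi(w)|_v\le-a_iH(n_i)\delta\le-\kappa\delta L/2.
$$
Using $\cP_i$ on $T_i$ and $\cP_0$ elsewhere, we get $-L\le|S|L-m\kappa\delta L/2$. Since $m\kappa\to\infty$, this is false for large $m$. The Proposition is proved. \qed

\section{Parametrization of sequences}\label{sec:param}

By (P1), the coordinates of a frame are algebraically independent over $K$. We first show that the factors in \eqref{eq:factor} cannot cancel each other.

\begin{lemma}\label{le:cancel}
Let $u\in\cH$ be written as in \eqref{eq:factor}.
\begin{itemize}
\item[(i)] Suppose that $e_f\ne0$, that no form of higher level than $f$ occurs, and that $|e_g|H_g=O(|e_f|H_f)$ for all $g$. Then
$$
\log|u|_v=-e_f\big(\lambda_v^+(f)+H_f\,\xi_v\big)\quad\text{with}\quad(|\xi_v|)_v\perp\Lambda(f).
$$
\item[(ii)] For every $f$ we have $|e_f|H_f=O\big(\sum_{v\nmid\infty}\big|\log|u|_v\big|\big)$.
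\end{itemize}
\end{lemma}

\begin{proof}
By (P2) and (P3), Lemma \ref{le:dom} applies to $x=\Lambda(f)$ up to the level of $f$. By \eqref{eq:FMT} and \eqref{eq:local}, it follows that $\Lambda(f)\perp(|\log|g(z)|_v+\lambda_v^+(g)|/H_g)_v$ for each $g$ which occurs. Also $\Lambda(f)\perp\Lambda(g)$ for $g\ne f$, and $\log|w|_v$ is supported on a fixed finite set. This proves (i).

For (ii), suppose that $U=\max_g|e_g|H_g$ is non-zero. Remove the factors with $|e_g|H_g=o(U)$, whose product has height $o(U)$. Apply (i) to a remaining form $f$ of highest level. With \eqref{eq:FMT} and (P2) it gives
$$
\sum_{v\nmid\infty}\big|\log|u|_v\big|\ge|e_f|N(f)-o(U),
$$
and $|e_f|N(f)\asymp U$.
\end{proof}

Taking $u=1$ in (ii), we see that the exponents $e_f$ in \eqref{eq:factor} are determined by $u$. For $u\in F_b^*$, those of level $b$ are the multiplicities of $u$ as a rational function of $\bz_b$. Moreover, $h(w)$ and all $|e_f|H_f$ are $O(h(u))$. Finally,
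\begin{equation}\label{eq:level}
h(u)\asymp H_b\qquad\text{for }u\in F_b\setminus F_{b-1}.
\end{equation}
Indeed, either a prime form of level $b$ occurs in $u$, or $u\in\bz_b^\mu F_{b-1}^*$ with $\mu\ne0$ and (F1) applies.

\begin{lemma}\label{le:extend}
For every frame and every $u$ in its hull, there is a frame whose field contains $F_B(u)$.
\end{lemma}

\begin{proof}
We use induction on the number of levels $b\ge1$ with $H_b=O(h(u))$. We may assume that $h(u)$ is unbounded, since otherwise $u\in K$. Write $u$ as in \eqref{eq:factor}. On a finitely generated group modulo torsion the height is equivalent to a norm. So $w$ is a product of powers $\gamma^e$ with $\gamma\in K^*$ and $|e|=O(h(u))$.

Suppose that no $H_b$ has the order of $h(u)$. Then all forms occurring in $u$ have $H_f=o(h(u))$. We insert $(u)$ as a new level, with scale $h(u)$, and (F1) and (F2) hold.

Suppose next that $H_b\asymp h(u)$. The exponents of level $b$ are bounded, hence constant. Dividing $u$ by the corresponding factors, which lie in $F_b$, leaves an element $u_1$ satisfying (F2) at level $b$. If $(\bz_b,u_1)$ satisfies (F1), we append $u_1$ to $\bz_b$. Otherwise
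$$
h(u_1^q\bz_b^{-\mu})=o(H_b)
$$
for some integer $q\ge1$ and some $\mu\in\Z^{r_b}$. In this case replace each coordinate $z=\prod\alpha^e$ of $\bz_b$, written as in (F2), by $z'=\prod\alpha^{\lfloor e/q\rfloor}$. The remainders of the exponents modulo $q$ are constant, so $z/z'^q\in F_{b-1}^*$. We obtain a frame with the same scales, whose fields contain the old ones. The element $u_1(\bz_b')^{-\mu}$ of its hull has height $o(H_b)$, and the induction hypothesis applies to it.
\end{proof}

\begin{lemma}\label{le:contain}
Any finitely many sequences in $\cA_k\cup\{0\}$ lie in the field of some frame.
\end{lemma}

\begin{proof}
Start with the empty frame and treat the non-zero sequences in turn. For each $n$ choose a chain $G_0\subset\dots\subset G_k$ for the $n$th term. If the sequences formed by the first $i-1$ adjoined sums lie in the field of the current frame, then every sequence of elements of the groups $G_{i-1}$ lies in its hull. By Lemma \ref{le:extend} we can adjoin the two summands of the $i$th sum, and hence the sum. After $k$ steps we adjoin the given sequence in the same way.
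\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take a frame from Lemma \ref{le:contain}, let $b$ be least such that all $\alpha_j$ lie in $F_b$, and put $F=F_b$. Then $b\ge1$, and $H\asymp H_b$ by \eqref{eq:level}. It remains to prove \eqref{eq:LD1} and \eqref{eq:LD2}. We write $\epsilon_v$ for various families with sum $o(H)$.

The derivation $\partial$ preserves $F_{b-1}$ and multiplies each monomial in $\bz_b$ by an integer. Hence every form $f$ over $F_{b-1}$ satisfies
$$
|\partial(f(z))|_v\le e^{\epsilon_v}\|f\|_v.
$$
Write $g=f_1(z)/f_2(z)$ with coprime forms over $F_{b-1}$. Then \eqref{eq:LD1} follows from (P2) for $f_1$ and $f_2$.

Choose distinct integers $c_1,c_2$ such that both forms $g_i=f_1+c_if_2$ have support $\supp f_1\cup\supp f_2$. They are coprime. Omitting the argument $z$, we have
$$
\frac{|\partial g|_v}{\max(1,|g|_v)^2}
=\frac{|f_2\,\partial f_1-f_1\,\partial f_2|_v}{\max_i|f_i|_v^2}
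\le e^{\epsilon_v}\frac{\|g_1\|_v}{\max_i|g_i|_v}
=\exp\big(\epsilon_v+\min_i\lambda_v(g_i)\big).
$$
Now \eqref{eq:LD2} follows from (P3).
\end{proof}

\section{Points on projective varieties}\label{sec:vojta}

\begin{proof}[Proof of Theorem \ref{th:vojta}]
Let $Y$ be an irreducible closed $K$-subvariety of $X$ of positive dimension, in which some subset of $X(\cA_k)$ is dense. There are only countably many proper closed $K$-subsets of $Y$. So we can choose a sequence $x$ in the dense subset which meets each of them only finitely often. Normalize one coordinate to be $1$; the others then lie in $\cA_{2k}\cup\{0\}$. Theorem \ref{th:main} applies to them, with $H\asymp h(x)$, and evaluation at $x$ embeds $K(Y)$ in the purely transcendental field $F$. This proves (i).

If (ii) fails, we may take $Y=X$ and a sequence $x$ of points outside $D$ which violate the inequality. Let $d=\dim X$. As the characteristic is zero, we can select $\partial_1,\dots,\partial_d$ among the derivations of Theorem \ref{th:main} whose restrictions to $K(X)$ are linearly independent over $F$. Then
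$$
J(a\,dg_1\wedge\dots\wedge dg_d)=a\det(\partial_ig_j)
$$
defines an injective $K(X)$-linear map from the rational $d$-forms on $X$ to $F$.

Cover $X$ by finitely many affine open sets $U_t$, each with regular functions $g_{t1},\dots,g_{td}$ such that $\eta_t=dg_{t1}\wedge\dots\wedge dg_{td}$ generates the canonical sheaf and $D$ is defined by a product $\pi_t$ of distinct $g_{tj}$. Write $O_v(1)$ for a quantity whose absolute value is bounded by a constant depending on $v$, this constant being zero for all but finitely many $v$. We use two standard facts \cite[Chapter 10]{La}. For each $x\in X(K)$ and each $v$ there is an index $t=t(x,v)$ such that $x\in U_t$ and fixed generators $g$ of the coordinate ring of $U_t$ satisfy $\log^+|g(x)|_v=O_v(1)$. For this $t$, a Weil function of a fixed divisor with equation $\pi$ on $U_t$ equals $-\log|\pi(x)|_v+O_v(1)$.

The canonical divisor $\operatorname{div}\eta_1$ has the equation $\eta_1/\eta_t$ on $U_t$. The product formula for $J(\eta_1)$ therefore gives
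$$
m_S(D,x)+h_{K_X}(x)=\sum_{v\in S}\log\left|\frac{J(\eta_{t(x,v)})}{\pi_{t(x,v)}}\right|_v+\sum_{v\notin S}\log|J(\eta_{t(x,v)})|_v+O(1).
$$
Each summand is the logarithm of the absolute value of a determinant. Its entries are $\partial_ig_{tj}$ or, for $v\in S$ only, $\partial_ig_{tj}/g_{tj}$. There are finitely many functions $g_{tj}$, and $\log^+|g_{tj}|_v=O_v(1)$ for $t=t(x,v)$. By \eqref{eq:LD1} and \eqref{eq:LD2}, the right-hand side is at most $o(h(x))$. This contradicts the choice of $x$.
\end{proof}

\section{Products of arbitrary powers}\label{sec:abc}

\begin{proof}[Proof of Theorem \ref{th:abc}]
Suppose that one of the assertions fails, and for each $n$ choose a counterexample with $C=n$. Since $G\subset\cA_{sk}$, Lemma \ref{le:contain} gives a frame whose field contains the $\alpha_j$ and the unknowns $x$ or $x_i$. Let $b$ be least such that the unknowns lie in $F_b$. Their largest height is unbounded, so $b\ge1$, and this height is $\asymp H_b$ by \eqref{eq:level}.

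The left-hand side of each inequality is $O(H_b)$. Hence $\fn=O(H_b)$, and in (iii) and (iv) even $\fn=o(H_b)$. By Lemma \ref{le:cancel}(ii), the exponents of each $\alpha_j$ satisfy $|e_f|H_f=O(\fn)$. So no level above $b$ occurs in any $\alpha_j$, and in (iii) and (iv) level $b$ does not occur either. By the uniqueness of the exponents, a prime form which occurs in a sequence of elements of $G$ must occur in some $\alpha_j$.

In (iii) and (iv) it follows that $x_i=c_i\bz_b^{\mu_i}$ with $c_i\in F_{b-1}^*$. In (iii), the terms with a given $\mu_i\ne0$ have sum zero by (P1). So all $\mu_i$ vanish, contrary to the choice of $b$.

In (iv), consider the forms $g_i=c_i\bZ_b^{\mu_i}-1$, which are non-zero because $x_i\ne1$. If they had a common factor, then $\mu_i=q_i\nu$ for some $\nu$ and non-zero integers $q_i$, and the binomials $c_iT^{q_i}-1$ would have a common root. This would give $x_1^{q_2}=x_2^{q_1}$. So $g_1,g_2$ are coprime. Since $\log^+|1-x_i|_v^{-1}\le\lambda_v^+(g_i)$, the left-hand side of (iv) is $o(H_b)$ by (P3), a contradiction.

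We turn to (i) and (ii). Let $\mathcal F$ be the set of prime forms of level $b$ occurring in $x$ or $1-x$, and let $\rho$ be their product. Choose $\partial=z_l\,\partial/\partial z_l$ with $z_l$ of level $b$ and $\partial x\ne0$. Then $\rho(z)\,\partial x/x$ and $\rho(z)\,\partial x/(1-x)$ are values of forms whose Newton polytopes lie in that of $\rho$. Their quotient is $(1-x)/x$. Therefore
\begin{equation}\label{eq:mason}
h(x)\le N(\rho)+o(H_b)=\sum_{f\in\mathcal F}N(f)+o(H_b).
\end{equation}

Suppose that a family $y$ satisfies
\begin{equation}\label{eq:cover}
\sum_v\min(\lambda_v^+(f),y_v)\ge N(f)-o(H_b)
\end{equation}
for all $f$ in a subset $\mathcal F'\subset\mathcal F$. At each place,
$$
\sum_{f\in\mathcal F'}\min(\lambda_v^+(f),y_v)\le y_v+\sum_{\substack{f,g\in\mathcal F'\\ f\ne g}}\min(\lambda_v^+(f),\lambda_v^+(g)).
$$
So (P3) gives $\sum_{f\in\mathcal F'}N(f)\le\sum_vy_v+o(H_b)$. By Lemma \ref{le:cancel}(i), \eqref{eq:FMT} and (P2), condition \eqref{eq:cover} holds in the following two cases, with $y_v=0$ at the places not mentioned:
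\begin{itemize}
\item $f$ occurs in some $\alpha_j$, and $y_v=\max_j\big|\log|\alpha_j|_v\big|$ for $v\nmid\infty$;
\item $f$ has positive multiplicity in $1-x$, and $y_v=\log^+|1-x|_v^{-1}$ for $v\notin S$.
\end{itemize}

In (i), the first case covers all of $\mathcal F$. Then \eqref{eq:mason} gives $h(x)\le\fn+o(h(x))$, a contradiction. In (ii), it covers the forms occurring in $x$. The others fall under the second case, since $x$ and $1-x$ have the same poles. Hence
$$
h(x)\le\fn+\sum_{v\notin S}\log^+|1-x|_v^{-1}+o(h(x)).
$$
The same sum over all places is $h(x)+O(1)$. So the sum over $S$ is at most $\fn+o(h(x))$, again a contradiction.
\end{proof}

\begin{proof}[Proof of the Corollary]
For positive integers $\alpha_j$ we have $\fn=\log\lcm(\alpha_1,\dots,\alpha_s)$. So (a) is Theorem \ref{th:abc}(i) for the number $a/c$. In (b) we have $1/p+1/q+1/r\le41/42$, hence $xyz\le(z^r)^{41/42}$, and we apply (a) with the bases $x,y,z$ and $\eps=1/42$. For (c), apply Theorem \ref{th:abc}(ii) to $y^q/x^p$, with $S$ the set of infinite places, and use $xy\le(x^p)^{1/p+1/q}$.
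\end{proof}

\section{Proof of Lemma \ref{le:key}}\label{sec:key}

We return to the notation of Section \ref{sec:product}. Let $\theta,\eta\in(0,1)$ be small numbers, to be chosen in this order. The letter $C$ stands for constants which may depend on the frame and on $f,g,S,m,\kappa$, but not on $\theta$, $\eta$, the indices or $L$. The $m$ copies contain $mB$ blocks $\beta$ of variables $Z$. We write $H_\beta=H_b(n_i)$ for the block of level $b$ in copy $i$. Let $\Delta$ be given by Lemma \ref{le:product} for these blocks and $\theta$, and put $\Omega=2\Delta$.

By (P1), there is an $\eta_0>0$ such that, for almost all $n$ and for all $b$, no non-zero polynomial over $K$ of degree at most $\Delta$ and height at most $\eta_0H_b(n)$ vanishes at $\bz_b(n)$. For otherwise the vanishing polynomials of least height, normalized to have a coefficient $1$, would define a form vanishing at $\bz_b$. Let $\mathcal N$ be a set in the ultrafilter on which this holds, on which the finitely many identities and $O$-estimates in use are valid, and on which
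$$
H_1\ge1/\eta,\quad H_b\ge\Omega H_{b-1},\quad \ell(A),\ell(A')\le\eta H,\quad \ell(\varphi)\le\eta H_\varphi,\quad\varphi(z)\ne0
$$
for all $b\ge1$ and all letters $\varphi$. Here $\ell(\varphi)$ refers to the variables $Z$. Since $A$ and $A'$ are $B$-moderate, every $\Pi\in\cE$ is a product of letters of the $m$ copies of the form
\begin{equation}\label{eq:letters}
\Pi=\prod_\varphi\varphi^{n_\varphi},\qquad|n_\varphi|\le CL/H_\varphi.
\end{equation}

\medskip
\noindent{\bf Step 1. The auxiliary function.}
We may replace each $\cP_j$ by a basis of its span chosen from it. We look for coefficients $p=(p_{j\Pi})$ such that
$$
P=\sum_{\Pi\in\cP_j}p_{j\Pi}\,\Pi
$$
is independent of $j$. This is a linear system in at most $(m+1)|\cB|$ unknowns, and by \eqref{eq:cell} its solution space has dimension at least $|\cB|/C$. Comparing coefficients of the monomials in $W$ gives equations of height at most $\sum_i(\ell(A_i)+\ell(A_i'))\le2m\eta L$. Since $\log|\cB|=O(\log L)$, Lemma \ref{le:siegel} yields, for large $L$, a solution with
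$$
P\ne0,\qquad h(p)\le C\eta L.
$$

\medskip
\noindent{\bf Step 2. A non-vanishing derivative.}
We now regard $P$ as a rational function of the $Z$, and all derivatives are taken in these variables. Put $P^*=P\prod_\varphi\varphi^{\lceil CL/H_\varphi\rceil}$, with $C$ as in \eqref{eq:letters}. This is a non-zero polynomial in the $Z$, and
$$
h(P^*)\le h(p)+\log|\cB|+C\sum_\varphi\ell(\varphi)L/H_\varphi\le C\eta L.
$$
Its degree in block $\beta$ is at most $d_\beta=\lceil CL/H_\beta\rceil$ for a suitable $C\ge1$. Order the blocks by increasing $H_\beta$. For large $L$ we then have $d_\beta\ge\Delta d_{\beta+1}$, and
$$
\Delta(d_1+h(P^*))/d_\beta\le C\Delta\eta H_\beta\le\eta_0H_\beta
$$
if $\eta$ is small enough in terms of $\theta$. By Lemma \ref{le:product}, some derivative $\partial^\tau P^*$ with $\sum_\beta|\tau_\beta|/d_\beta\le\theta$ is non-zero at $z$. As $P$ is regular at $z$, Leibniz' rule gives a multi-index $\tau$ with
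$$
\xi:=\frac{\partial^\tau P(z)}{\tau!}\ne0,\qquad\sum_\beta|\tau_\beta|H_\beta\le C\theta L.
$$

\medskip
\noindent{\bf Step 3. The cost of differentiating.}
For $\Pi\in\cE$, regarded as a function of the $Z$, let $q_\Pi$ be the coefficient of $X^\tau$ in $\Pi(z+X)/\Pi(z)$. For a letter $\varphi$ in block $\beta$ write
$$
\varphi(z+X)/\varphi(z)=1+\sum_{\mu\ne0}a_{\varphi\mu}X^\mu.
$$
This sum involves only the variables of block $\beta$. It has at most $C$ terms, and its coefficients have height at most $CH_\beta$. Let $\rho_{\beta v}$ be the maximum of $1$ and all $|a_{\varphi\mu}|_v$ for the letters in this block. Then $\sum_v\log\rho_{\beta v}\le CH_\beta$.

Binomial coefficients with integer upper entry are integers. So \eqref{eq:letters} gives $|q_\Pi|_v\le\prod_\beta\rho_{\beta v}^{|\tau_\beta|}$ at a finite place. At an infinite place, each quotient $\varphi(z+X)/\varphi(z)$ has modulus between $1/2$ and $2$ on the polydisc with radii $(2C)^{-1}\rho_{\beta v}^{-1/\sigma_v}$. Cauchy's estimate gives
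$$
|q_\Pi|_v\le\Big(2^{\sum|n_\varphi|}(2C)^{|\tau|}\Big)^{\sigma_v}\prod_\beta\rho_{\beta v}^{|\tau_\beta|}.
$$
Since $\sum|n_\varphi|\le C\eta L$, we conclude that
$$
\sum_v\log^+\max_{\Pi\in\cE}|q_\Pi|_v\le C(\eta+\theta)L.
$$

\medskip
\noindent{\bf Step 4. The product formula.}
The value of $\Pi$ at $Z=z$ is its value $\Pi(w)$ at $W=w$. Thus for every $j$,
$$
\xi=\sum_{\Pi\in\cP_j}p_{j\Pi}\,q_\Pi\,\Pi(w).
$$
At each place we use the most favourable $j$. Since $\xi\ne0$,
$$
0=\sum_v\log|\xi|_v\le\sum_v\min_j\max_{\Pi\in\cP_j}\log|\Pi(w)|_v+C(\eta+\theta)L.
$$
Choose first $\theta$ and then $\eta$ so small that $C(\eta+\theta)\le1$ and the condition of Step 2 holds. This proves the lemma, and completes the proofs of Theorems \ref{th:main}--\ref{th:abc}. \qed

\end{document}
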